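\documentclass[12pt]{amsart}

\usepackage{a4wide}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\newtheorem{expl}[thm]{Example}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\F{\mathbb F}
\def\A{\mathcal A}
\def\B{\mathcal B}
\def\LL{\mathcal L}
\def\mm{\mathfrak m}
\def\e{\mathb{e}}
\def\e{\mathbf e}
\def\pr{\operatorname{pr}}
\def\tr{\operatorname{tr}}

\begin{document}

\title{Coincidence ranks of homological Pisot substitutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{37B52, 37B10, 11R06, 11S05}
\keywords{Pisot substitutions, coincidence rank, pure discrete spectrum, $p$-adic numbers, Newton polygons}

\begin{abstract}
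We prove the Coincidence Rank Conjecture of Barge, Bruin, Jones and Sadun in a stronger form: the coincidence rank of a homological Pisot substitution divides a power of its dilatation. In particular, the spectrum is pure discrete if the dilatation is a unit. We also show that this restriction on the prime factors of the rank is optimal.
\end{abstract}
\maketitle

\section{Introduction}
Let $\sigma$ be a primitive substitution whose dilatation $\beta$ is a Pisot number with minimal polynomial
\begin{equation}\label{minpol}
P(x)=x^d-c_1x^{d-1}-\cdots-c_d .
\end{equation}
The substitution generates a space $\Omega$ of tilings of the line, on which $\R$ acts by translation. The map from $\Omega$ onto its maximal equicontinuous factor is almost everywhere $m$-to-one for some integer $m$, called the \emph{coincidence rank}. The spectrum of the flow is pure discrete if and only if $m=1$ (\emph{cf.}~\cite{BBK,BKe,BKw}).

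The classical Pisot substitution conjecture concerns substitutions with irreducible characteristic polynomial (\emph{cf.}~\cite{ABBLS}). Irreducibility is not an invariant of the flow. For this reason, Barge, Bruin, Jones and Sadun~\cite{BBJS} introduced the class of \emph{homological Pisot substitutions}, which is defined by the condition
$$
\dim\check H^1(\Omega;\Q)=d
$$
on the \v Cech cohomology. They found members of this class with $m=3$. None of their examples has a unit dilatation, and they were led to the \emph{Coincidence Rank Conjecture}: for every homological Pisot substitution, $m$ divides a power of the norm $\pm c_d$ of $\beta$. For units, it asserts that the spectrum is pure discrete. This case is known as the \emph{Homological Pisot Conjecture} (\emph{cf.}~\cite{ABBLS}).

The Coincidence Rank Conjecture is proved in \cite{BBJS} for $d=1$. Barge~\cite{Barge15} settled the case $m=2$, by showing that $\dim\check H^1(\Omega;\Q)\geq2d-1$ whenever $m=2$ and the norm is odd. He also obtained $m=1$ for the substitutions that come from Pisot beta-expansions~\cite{Barge18}. To our knowledge, these are the only general results on the conjecture, and they leave it open for $d\geq2$ and $m\geq3$. There is a parallel in symbolic dynamics: by a theorem of Boyle~\cite{Boyle}, the degree of an endomorphism of an irreducible sofic shift of entropy $\log\beta$ divides a power of $\gcd(c_1,\ldots,c_d)$.

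In this article, we prove both conjectures. In Theorem~\ref{thmmain}, we show more, namely that the coincidence rank of a homological Pisot substitution divides a power of $\gcd(c_1,\ldots,c_d)$. This is derived from Theorem~\ref{thmlocal}, which applies to all Pisot substitutions and treats one prime at a time. By Theorem~\ref{thmchar}, no further prime can be excluded.

Our approach has points in common with the work of Scheicher, Sirvent and Surer~\cite{SSS} on beta-expansions of $p$-adic numbers. They follow an orbit through all conjugates of the base, archimedean and non-archimedean, and they sort the latter by means of the Newton polygon. Both kinds of conjugates also matter for the inflation of tiles. The archimedean conjugates confine the relative positions of tiles to a finite set, as in the periodicity theorems of \cite{Bertrand,SSS,Schmidt}. This produces a finitely generated module on which the inflation acts. We then iterate this action $p$-adically. Everything that belongs to eigenvalues of $p$-adic absolute value less than one dies out, and the remainder is small enough to be computed.

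Section~2 collects definitions and known facts. In Section~3, we represent tiles by functions on an $m$-fold copy of the line. Section~4 contains the $p$-adic argument and the proof of the conjectures. In Section~5, we construct homological Pisot substitutions whose coincidence rank has a prescribed divisor.

\section{Definitions and known results}
A \emph{substitution} $\sigma$ maps each letter of a finite alphabet $\A$ to a non-empty word. The entry $M_{ba}$ of its incidence matrix $M$ counts the letters $b$ in $\sigma(a)$. We call $\sigma$ a \emph{Pisot substitution} if $M$ is primitive and its Perron eigenvalue $\beta$, the \emph{dilatation}, is a Pisot number. Rational integers $\beta\geq2$ are allowed, and the characteristic polynomial of $M$ may be reducible. Recall that every power $\beta^k$, $k\geq1$, is a Pisot number of the same degree $d$.

Choose positive lengths $\ell_a\in\Q(\beta)$ with $\beta\ell_a=\sum_bM_{ba}\ell_b$, and let
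$$
G:=\sum_{a\in\A}\Z\,\ell_a .
$$
Then $\beta G\subset G$, and $G$ is a free abelian group of rank $d$.

A \emph{tile} is a pair $\tau=(x,a)\in\R\times\A$. Its support is $[x,x+\ell_a)$. If $\sigma(a)=b_1\cdots b_k$, the \emph{inflation} $\Phi(\tau)$ consists of the tiles
$$
(\beta x+\delta_j,\,b_j),\qquad\delta_j:=\ell_{b_1}+\cdots+\ell_{b_{j-1}},\qquad1\leq j\leq k .
$$
The numbers $\delta_j$ that occur form a finite digit set $\mathcal N\subset G$ with $0\in\mathcal N$. The space $\Omega$ consists of the tilings of $\R$ in which every finite patch is, up to translation, part of some $\Phi^n(\tau)$. The endpoints of the tiles of a tiling are its \emph{vertices}. With the usual topology, $\Omega$ is compact, the translation flow is minimal, and $\Phi$ acts continuously on $\Omega$.

Let $\pi:\Omega\to Z$ be the maximal equicontinuous factor. Thus $Z$ is a compact abelian group, and
$$
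\pi(T+t)=\pi(T)+\iota(t)
$$
for a homomorphism $\iota:\R\to Z$. If the tilings are periodic, then $\pi$ is bijective and the coincidence rank is one. Otherwise, we call $\sigma$ \emph{aperiodic}.

\begin{thm}[\emph{cf.}~\cite{BBK,Barge15,BKe,Mosse}]\label{known}
Let $\sigma$ be an aperiodic Pisot substitution.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $\Phi$ is a homeomorphism of $\Omega$, and it maps fibres of $\pi$ onto fibres of $\pi$.
\item Almost all fibres of $\pi$ have the same finite cardinality $m$, the coincidence rank. It equals the largest number of tilings in a common fibre no two of which share a tile. The spectrum is pure discrete if and only if $m=1$.
\item If $\pi(T)=\pi(T')$ and $C>0$, then there are $S,S'\in\Omega$ which share a tile and agree on $[-C,C]$ with $T$ and $T'$, respectively.
\end{enumerate}
\end{thm}

\begin{defn}
Suppose that the letters are the edges of a connected directed graph $\Gamma$, and that each $\sigma(a)$ is a path with the same endpoints as $a$. We say that $\sigma$ is \emph{proper on $\Gamma$} if the first letter of $\sigma(a)$ depends only on the initial vertex of $a$, and the last letter only on the terminal vertex. If $\Gamma$ has a single vertex, then $\sigma$ is called \emph{proper}.
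\end{defn}

\begin{thm}[\emph{cf.}~\cite{AP,BD01,DHS}]\label{knownproper}
Let $\sigma$ be an aperiodic Pisot substitution.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item The flow on $\Omega$ is conjugate to the flow of a proper Pisot substitution whose dilatation is a power of $\beta$.
\item If $\sigma$ is proper on $\Gamma$, then $\Omega$ is the inverse limit of $\Gamma$ under $\sigma$. Hence, for every field $K$, the dimension of $\check H^1(\Omega;K)$ is the rank of $\sigma^n$ on $H_1(\Gamma;K)$ for large $n$.
\end{enumerate}
\end{thm}

The next lemma is the finiteness argument behind the theorem of Bertrand and Schmidt~\cite{Bertrand,Schmidt}. For its use in tiling theory, see \cite{Solomyak}.

\begin{lem}\label{finite}
Let $x_0\in G$, let $C>0$ and let $\mathcal D\subset G$ be finite. Then the interval $[-C,C]$ contains only finitely many numbers of the form
$$
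\beta^nx_0+\sum_{j=0}^{n-1}\delta_j\beta^j\qquad(n\geq0,\ \delta_j\in\mathcal D).
$$
\end{lem}
\begin{proof}
The other archimedean conjugates of $\beta$ lie inside the unit circle. Therefore the numbers in question are bounded in every embedding of $\Q(\beta)$ into $\mathbb C$. They belong to $G$, which is a lattice in $\Q(\beta)\otimes\R$.
\end{proof}

We turn to the non-archimedean conjugates.

\begin{defn}
For a prime $p$, let $r_p(\beta)$ be the number of roots of $P$ in $\overline{\Q}_p$ that have $p$-adic absolute value $1$.
\end{defn}

This is the length of the horizontal edge of the Newton polygon of $P$, or equivalently the number of non-zero roots of $P$ modulo $p$, counted with multiplicity. We have $r_p(\beta^k)=r_p(\beta)$ for $k\geq1$, and
\begin{equation}\label{newton}
r_p(\beta)=0\quad\Longleftrightarrow\quad p\mid\gcd(c_1,\ldots,c_d).
\end{equation}

\begin{prop}\label{modp}
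For an aperiodic homological Pisot substitution and every prime $p$, we have $\dim\check H^1(\Omega;\F_p)=r_p(\beta)$.
\end{prop}
\begin{proof}
By Theorem~\ref{knownproper}, we can assume that $\sigma$ is proper. Then $\dim\check H^1(\Omega;K)$ is the number of non-zero eigenvalues of $M$ over $K$. Taking $K=\Q$, we see that the characteristic polynomial of $M$ has the form $x^sP(x)$. Now take $K=\F_p$.
\end{proof}

\section{Layers and the module of tiles}
Throughout this section, $\sigma$ is a proper aperiodic Pisot substitution with coincidence rank $m$. A \emph{$G$-tile} is a tile $(g,a)$ with $g\in G$. It need not belong to any particular tiling.

\begin{defn}
Two $G$-tiles $\tau,\tau'$ whose supports contain $t$ are \emph{coincident at $t$} if, for some $n\geq0$, the patches $\Phi^n(\tau)$ and $\Phi^n(\tau')$ have the same tile at $\beta^nt$.

A \emph{stack} is a tuple $\kappa=(\tau_1,\ldots,\tau_k)$ of $G$-tiles whose supports have a non-empty intersection $J(\kappa)$. A stack $(\tau_1',\ldots,\tau_k')$ with $\tau_i'\in\Phi^n(\tau_i)$ for all $i$ is an \emph{$n$th descendant} of $\kappa$. The stack $\kappa$ is a \emph{clique} if no two of its entries are coincident at any point of $J(\kappa)$.
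\end{defn}

Maximal families of non-coincident tiles were introduced in \cite{BD02,BKw}. Note that descendants of cliques are cliques, and that $\beta^nJ(\kappa)$ is the disjoint union of the half-open intervals $J(\kappa')$, where $\kappa'$ runs through the $n$th descendants of $\kappa$.

\begin{lem}\label{descfinite}
Up to translation, a stack has only finitely many descendants.
\end{lem}
\begin{proof}
The left endpoints of two entries of a descendant differ by less than $\max_a\ell_a$. Their difference has the form considered in Lemma~\ref{finite}, with $\mathcal D=\mathcal N-\mathcal N$.
\end{proof}

\begin{prop}\label{cliquesize}
The largest size of a clique is $m$.
\end{prop}
\begin{proof}
Since $\sigma$ is proper, there is a tiling $T_0$ such that $\Phi^nT\to T_0$ for every $T\in\Omega$ that has a vertex at $0$. Let $T$ contain the tile $(0,a)$. Applying this to $T$ and to $T-\ell_a$, we obtain $\iota(\beta^n\ell_a)\to0$. Hence $\iota(\beta^ng)\to0$ for all $g\in G$, and so
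\begin{equation}\label{conv}
\pi(\Phi^nT)\to\pi(T_0)\quad\mbox{for all $T\in\Omega$ with vertices in $G$.}
\end{equation}

Let $\kappa=(\tau_1,\ldots,\tau_k)$ be a clique and let $t$ be an inner point of $J(\kappa)$. Choose $T_i\in\Omega$ with $\tau_i\in T_i$. Along a subsequence, the tilings $\Phi^n(T_i-t)$ converge to tilings $S_i$. By \eqref{conv}, all $S_i$ lie in one fibre. If two of them shared a tile, then descendants of $\kappa$ would have two entries with the same letter and arbitrarily close left endpoints. By Lemma~\ref{descfinite}, these entries would eventually be equal, which is impossible. Thus $k\leq m$ by Theorem~\ref{known}~(ii).

Conversely, let $T_1,\ldots,T_m$ lie in one fibre, no two of them sharing a tile. For $n\geq0$, the tilings $\Phi^{-n}T_i$ also lie in one fibre. Let $\kappa_n$ be the tuple of their tiles at $0$. Two vertices of one tiling differ by a number $\sum_j\delta_j\beta^j$ with $\delta_j\in\mathcal N-\mathcal N$. By Theorem~\ref{known}~(iii), the left endpoints of two entries of $\kappa_n$ differ by a difference of two such numbers. By Lemma~\ref{finite}, there is therefore a stack $\kappa$ which is a translate of $\kappa_n$ for infinitely many $n$. If two entries of $\kappa$ were coincident somewhere, two of the $T_i$ would share a tile. Hence $\kappa$ is a clique.
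\end{proof}

Coincidence at $t$ is an equivalence relation on the $G$-tiles whose supports contain $t$. Let $X_t$ be the set of its classes, which we call the \emph{layers} over $t$. Translation by $g\in G$ induces a bijection $X_t\to X_{t+g}$, and inflation induces an injection $X_t\to X_{\beta t}$. Let
$$
\Xi:=\{t\in\R:\#X_t=m\}.
$$

\begin{lem}\label{generic}
The set $\Xi$ is dense in $\R$, and $\Xi+G=\Xi$. If $t\in\Xi$, then $t/\beta\in\Xi$, and inflation maps $X_{t/\beta}$ bijectively onto $X_t$.
\end{lem}
\begin{proof}
Let $\kappa$ be a clique of size $m$. For large $n$, the translates of $\beta^nJ(\kappa)$ by $G$ cover $\R$. Hence $\#X_t\geq m$ for all $t$. This gives all assertions except the density.

Let $\kappa$ now be a stack of size $m+1$. The set of $t\in J(\kappa)$ at which two of its entries are coincident is a union of non-degenerate intervals. It is dense in $J(\kappa)$. Indeed, if it missed an interval $I\subset J(\kappa)$, then for large $n$ some $n$th descendant $\kappa'$ would satisfy $J(\kappa')\subset\beta^nI$, and $\kappa'$ would be a clique of size $m+1$. Thus the complement of this set in $J(\kappa)$ is nowhere dense. There are countably many stacks, so $\Xi$ is dense by Baire's theorem.
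\end{proof}

Let $R:=\Z[G]$ be the ring of Laurent polynomials $h=\sum_{g\in G}h_gz^g$. We write $h(1):=\sum_gh_g$ and
$$
I:=\{h\in R:h(1)=0\}.
$$
Let $\LL$ be the group of integer-valued functions on the disjoint union of the $X_t$, $t\in\Xi$, that vanish on $X_t$ for all sufficiently negative $t$. It is an $R$-module, where $z^g$ acts as translation by $g$. The functions with values in $\F_p$ form in the same way the module $\LL/p\LL$.

\begin{lem}\label{torsionfree}
$\LL$ is torsion-free over $R$, and $\LL/p\LL$ is torsion-free over $R/pR$.
\end{lem}
\begin{proof}
The proof is the same in both cases. Let $f\neq0$ and $h\neq0$. Let $t_0$ be the infimum of the $t\in\Xi$ such that $f$ does not vanish on $X_t$. Let $g_0$ be the smallest exponent occurring in $h$, and choose $\eta>0$ such that all other exponents exceed $g_0+\eta$. There is a $t<t_0+\eta$ such that $f$ does not vanish on $X_t$. On $X_{t+g_0}$, we have $hf=h_{g_0}z^{g_0}f\neq0$.
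\end{proof}

Transporting functions by the bijections $X_{t/\beta}\to X_t$ defines an additive map $E:\LL\to\LL$. We also write $E$ for the ring endomorphism of $R$ given by $z^g\mapsto z^{\beta g}$. Then
\begin{equation}\label{semilinear}
E(hf)=E(h)E(f).
\end{equation}
For a $G$-tile $\tau$, let $f_\tau\in\LL$ be the indicator function of the set of layers that contain $\tau$. Put $f_a:=f_{(0,a)}$, so that $f_{(g,a)}=z^gf_a$. We have
\begin{equation}\label{Etile}
Ef_\tau=\sum_{\tau'\in\Phi(\tau)}f_{\tau'} .
\end{equation}
Hence the \emph{module of tiles}
$$
F:=\sum_{a\in\A}Rf_a
$$
satisfies $EF\subset F$. If $\sigma$ is replaced by $\sigma^k$, then $G$, the layers and $F$ do not change, and $E$ is replaced by $E^k$.

\begin{prop}\label{module}
After replacing $\sigma$ by a power, there is a $u\in\LL$ such that the module $U:=F+Ru$ has the following properties.
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
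\item $EU\subset U$.
\item There are linearly independent $g_1,\ldots,g_d\in G$ with $(1-z^{g_j})u\in F$.
\item There is an $R$-linear map $\partial:U\to R$ that commutes with $E$ and satisfies
$$
\partial f_a=1-z^{\ell_a},\qquad(\partial u)(1)=m .
$$
\item Each $f\in U$ has a constant value $\varepsilon(f)$ on all $X_t$ with $t$ large. We have $\varepsilon(u)=1$, $\varepsilon(F)=0$, $\varepsilon(Ef)=\varepsilon(f)$ and $\varepsilon(hf)=h(1)\varepsilon(f)$.
\end{enumerate}
\end{prop}
\begin{proof}
Let $\kappa=(\tau_1,\ldots,\tau_m)$ be a clique of size $m$. For $t\in\Xi\cap J(\kappa)$, each layer over $t$ contains exactly one $\tau_i$. Therefore we can define $u_\kappa\in\LL$ on $X_t$ by
\begin{equation}\label{defu}
u_\kappa:=\begin{cases}
f_{\tau_1}+\cdots+f_{\tau_m},&\mbox{if }t<\sup J(\kappa);\\
1,&\mbox{if }t\geq\min J(\kappa).
\end{cases}
\end{equation}
Clearly $u_{\kappa+g}=z^gu_\kappa$. If $\kappa'=(\tau_1',\ldots,\tau_m')$ is an $n$th descendant of $\kappa$, then
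\begin{equation}\label{Eu}
E^nu_\kappa-u_{\kappa'}=\sum_{i=1}^m\ \sum_{\substack{\tau\in\Phi^n(\tau_i)\\ \tau\text{ left of }\tau_i'}}f_\tau\ \in\ F .
\end{equation}
Indeed, for $t\geq\min J(\kappa')$ both $E^nu_\kappa$ and $u_{\kappa'}$ equal $1$ on $X_t$, and the sum vanishes. For $t<\min J(\kappa')$, the identity follows from \eqref{Etile} and the first line of \eqref{defu}.

Consider the directed graph whose vertices are the translation classes of the descendants of a clique of size $m$, with an edge from each class to those of its first descendants. It is finite by Lemma~\ref{descfinite}, and every vertex has an outgoing edge. Choose a strongly connected component that no edge leaves, and a clique $\kappa_0$ in it. The number of $n$th descendants of $\kappa_0$ tends to infinity. So for some $n$, two of them have the form $\kappa$ and $\kappa+g$ with $0\neq g\in G$. Put $u:=u_\kappa$. By \eqref{Eu},
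$$
(1-z^g)u\in F .
$$
By the choice of the component, $\kappa$ has a $k$th descendant $\kappa+g_0$ for some $k\geq1$ and $g_0\in G$. Replace $\sigma$ by $\sigma^k$, and thus $\beta$ by $\beta^k$. Then $Eu-z^{g_0}u\in F$, which proves (i).

If $(1-z^{g'})u\in F$, then applying $E$ gives $(1-z^{\beta g'})u\in F$. Since $\beta$ has degree $d$, we obtain (ii) with $g_j:=\beta^{j-1}g$.

For $f\in\LL$ and $t\in\Xi$, let $(\Sigma f)(t)$ be the sum of the values of $f$ on $X_t$. Then $\Sigma f_a$ is the indicator function of $[0,\ell_a)$, and $(\Sigma u)(t)$ is the number of entries of $\kappa$ whose left endpoint is at most $t$. As $\Xi$ is dense, for each $f\in U$ there is a unique $h\in R$ with
$$
(\Sigma f)(t)=\sum_{g\leq t}h_g\qquad(t\in\Xi).
$$
Put $\partial f:=h$. This map is $R$-linear, and it commutes with $E$ because $(\Sigma Ef)(t)=(\Sigma f)(t/\beta)$. This proves (iii). Finally, (iv) is immediate from \eqref{defu}.
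\end{proof}

\section{Prime factors of the coincidence rank}
The following theorem is the heart of the article. The substitution is not assumed to be homological Pisot.

\begin{thm}\label{thmlocal}
Let $\sigma$ be a Pisot substitution with dilatation $\beta$, and let $p$ be a prime. If
$$
\dim\check H^1(\Omega;\F_p)=r_p(\beta)\geq1,
$$
then $p$ does not divide the coincidence rank of $\sigma$.
\end{thm}
\begin{proof}
We can assume that $\sigma$ is aperiodic. By Theorem~\ref{knownproper}, we can also assume that $\sigma$ is proper and that Proposition~\ref{module} holds for $\sigma$ itself. Put $r:=r_p(\beta)$. The hypothesis says that $M^n$ has rank $r$ modulo $p$ for large $n$.

Let $\mm:=pR+I$. For a finitely generated $R$-module $V$, denote its $\mm$-adic completion by $\hat V$. Then $\hat R\cong\Z_p[[x_1,\ldots,x_d]]$, we have $\hat V=V\otimes_R\hat R$, and completion is exact (\emph{cf.}~\cite[\S8]{Matsumura}). We keep the symbols of maps for their completions, so that $h(1)\in\Z_p$ is defined for $h\in\hat R$.

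Let $\bar U$ be the image of $U$ in $\LL/p\LL$. A finitely generated torsion-free module over a domain embeds into a free module of finite rank. Hence Lemma~\ref{torsionfree} yields that
\begin{equation}\label{tf}
\hat U\mbox{ is torsion-free over }\hat R,\qquad\hat{\bar U}\mbox{ is torsion-free over }\hat R/p\hat R .
\end{equation}

The next lemma removes the $p$-adically contracting part of $E$. It is a semilinear form of Hida's ordinary projector (\emph{cf.}~\cite[Chapter~7]{Hida}).

\begin{lem}\label{projector}
Let $V$ be a finitely generated $R$-module with an additive map $E:V\to V$ that satisfies \eqref{semilinear}. Then
$$
\e(v):=\lim_{n\to\infty}E^{n!}v
$$
exists for all $v\in\hat V$. The map $\e$ is additive and idempotent, and $\e(hv)=\e(h)\e(v)$ for $h\in\hat R$. It commutes with the completion of every $R$-linear map that commutes with $E$.
\end{lem}
\begin{proof}
Since $E\mm\subset\mm$, the map $E$ acts on each of the finite sets $V/\mm^kV$. For a self-map of a finite set, the powers $E^{n!}$ are eventually constant and idempotent. The remaining assertions hold for $E^{n!}$ and pass to the limit.
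\end{proof}

We resume the proof of Theorem~\ref{thmlocal}. Put
$$
R^\circ:=\e\hat R,\qquad F^\circ:=\e\hat F,\qquad u^\circ:=\e(u),\qquad U^\circ:=\e\hat U=F^\circ+R^\circ u^\circ .
$$
The ring $R^\circ$ is both a subring and a quotient of $\hat R$. So it is a local domain with maximal ideal $\e\hat\mm$, and $F^\circ$ is a finitely generated $R^\circ$-module. Note that $\e(h)(1)=h(1)$ and $\varepsilon(\e f)=\varepsilon(f)$.

The isomorphism $I/I^2\cong G$ gives a map
$$
D:\hat I\to G_p:=G\otimes\Z_p,\qquad D(1-z^g)=g,\qquad D(hy)=h(1)Dy,
$$
where $h\in\hat R$ and $y\in\hat I$. It satisfies $DE=\beta D$. Hence $D\e=\e D$, where $\e=\lim\beta^{n!}$ on $G_p$. The characteristic polynomial of $\beta$ on $G$ is $P$. Therefore $\e G_p$ is a direct summand of $G_p$ of rank $r$.

\smallskip
First we show that $F^\circ$ is generated by $r$ elements. By \eqref{Etile}, the map $a\mapsto f_a$ presents $F/\mm F$ as a quotient of $\F_p^{\A}$, with $E$ induced by $M$. So $\e(F/\mm F)$ has dimension at most $r$. Choose $\varphi_1,\ldots,\varphi_r\in F^\circ$ whose classes span it. Each $f\in F^\circ$ lies in $\sum_i\Z\varphi_i+\mm\hat F$. Applying $\e$, we see that it lies in $\sum_i\Z\varphi_i+(\e\hat\mm)F^\circ$. By Nakayama's lemma, the $\varphi_i$ generate $F^\circ$ over $R^\circ$.

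\smallskip
Next we show that
\begin{equation}\label{inj}
\partial\mbox{ is injective on }U^\circ .
\end{equation}
The elements $g_j$ of Proposition~\ref{module}~(ii) span $G\otimes\Q$. After renumbering, $\e g_1,\ldots,\e g_r$ are linearly independent over $\Z_p$. Since $(1-z^{g_j})u\in F$, there is an $r\times r$ matrix $A$ over $R^\circ$ with
\begin{equation}\label{matrixA}
\e(1-z^{g_j})\,u^\circ=\sum_{i=1}^rA_{ji}\varphi_i\qquad(1\leq j\leq r).
\end{equation}
We have $\partial\hat F\subset\hat I$ and $(\partial u^\circ)(1)=m$. Applying $D\partial$ to \eqref{matrixA}, we get
$$
m\,\e g_j=\sum_{i=1}^rA_{ji}(1)\,D\partial\varphi_i\qquad(1\leq j\leq r).
$$
The left-hand sides are linearly independent. Thus $(\det A)(1)\neq0$, and in particular $\det A\neq0$. By Cramer's rule, \eqref{matrixA} implies
$$
(\det A)\,U^\circ\subset R^\circ u^\circ .
$$
Now let $f\in U^\circ$ with $\partial f=0$, and write $(\det A)f=hu^\circ$. Then $h\,\partial u^\circ=0$. Since $\partial u^\circ\neq0$, we have $h=0$, and \eqref{tf} gives $f=0$. This proves \eqref{inj}.

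\smallskip
Finally, we reduce modulo $p$. The lengths $\ell_a$ generate $G$, so $\partial F=I$. Choose $f\in F$ with $\partial f=\partial u-m$, and put $v:=u-f$. Then
$$
\partial v=m\qquad\mbox{and}\qquad\varepsilon(v)=1 .
$$
Since $r\geq1$, there is a letter $a$ with $\e\ell_a\notin pG_p$. Put $y:=\e(1-z^{\ell_a})$. Then $y\notin p\hat R$, because $y=ph$ would imply $h\in\hat I$ and $\e\ell_a=Dy=pDh$. The element $(1-z^{\ell_a})v-mf_a$ of $U$ lies in the kernel of $\partial$. By \eqref{inj}, it is annihilated by $\e$, that is,
\begin{equation}\label{key}
y\,\e(v)=m\,\e(f_a).
\end{equation}
Suppose that $p\mid m$. By \eqref{key}, the image of $\e(v)$ in $\hat{\bar U}$ is annihilated by $y$. By \eqref{tf}, this image is zero. On the other hand, $\varepsilon(f)$ is a value of the function $f$, so the reduction of $\varepsilon$ modulo $p$ factors through $\bar U$, and its completion factors through $\hat{\bar U}$. Hence $p$ divides $\varepsilon(\e v)=1$, a contradiction.
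\end{proof}

We can now prove the main result.

\begin{thm}\label{thmmain}
Let $\sigma$ be a homological Pisot substitution whose dilatation $\beta$ has the minimal polynomial \eqref{minpol}, and let $m$ be its coincidence rank. Then $m$ divides a power of $\gcd(c_1,\ldots,c_d)$. In particular,
\begin{enumerate}
\renewcommand{\labelenumi}{(\roman{enumi})}
\item $m$ divides a power of the norm of $\beta$;
\item $m$ divides a power of $\beta$ in the ring $\Z[\beta]$;
\item if $\beta$ is a unit, then the flow on $\Omega$ has pure discrete spectrum.
\end{enumerate}
\end{thm}
\begin{proof}
We can assume that $\sigma$ is aperiodic. Let $p$ be a prime factor of $m$. By Proposition~\ref{modp} and Theorem~\ref{thmlocal}, we have $r_p(\beta)=0$. By \eqref{newton}, $p$ divides all $c_i$. This proves the first assertion and (i). Since $\beta^d=c_1\beta^{d-1}+\cdots+c_d\in p\Z[\beta]$, we obtain (ii). If $\beta$ is a unit, then $m=1$ by (i), and (iii) follows from Theorem~\ref{known}~(ii).
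\end{proof}

\begin{expl}
Let $\beta>1$ satisfy $\beta^2=7\beta+6$. This is a Pisot number of norm $-6$. The Coincidence Rank Conjecture would allow every rank $2^i3^j$. By Theorem~\ref{thmmain}, all homological Pisot substitutions with dilatation $\beta$ have pure discrete spectrum.
\end{expl}

\begin{rem}
For a general Pisot substitution, let $P(x)Q(x)$ be the characteristic polynomial of a proper presentation. Theorem~\ref{thmlocal} says that, for each prime $p$ dividing the coincidence rank, either $P$ is a power of $x$ modulo $p$, or $Q$ is not. In the case $m=2$ with odd norm, the bound $2d-1$ of \cite{Barge15} on the dimension of the cohomology is more precise than ours.
\end{rem}

\section{Covers and large coincidence ranks}
In this section, we show that every prime allowed by Theorem~\ref{thmmain} does occur. As in \cite{BBJS}, where triple covers are used, we lift a proper substitution to a finite cover.

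Let $n\geq8$, and let the alternating group $\mathfrak A=\mathfrak A_n$ act on $\{1,\ldots,n\}$ from the right. Let $\B$ be a finite alphabet, and choose generators $\rho_b$, $b\in\B$, of $\mathfrak A$. We use two directed graphs. The graph $\Gamma$ has vertices $1,\ldots,n$ and edges $(i,b)$ from $i$ to $i\rho_b$. The Cayley graph $\Delta$ has vertices $\gamma\in\mathfrak A$ and edges $(\gamma,b)$ from $\gamma$ to $\gamma\rho_b$. For each $i$, the map $\gamma\mapsto i\gamma$ induces a graph map $q_i:\Delta\to\Gamma$. All chains have integer coefficients. Define linear maps between the $1$-chains of $\Gamma$ and $\Z^{\B}$ by
$$
\pr(i,b):=b,\qquad\tr(b):=\sum_{i=1}^n(i,b).
$$
The chains $\tr(x)$ are cycles, and $\pr\tr(x)=nx$.

\begin{lem}\label{lift}
Let $x\in\Z^{\B}$, and let $\zeta_1,\ldots,\zeta_n$ be cycles of $\Gamma$ with $\pr\zeta_i=x$ for all $i$ and $\sum_i\zeta_i=\tr(x)$. Then there is a cycle $\zeta$ of $\Delta$ with $q_i\zeta=\zeta_i$ for all $i$.
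\end{lem}
\begin{proof}
Let $\Lambda$ be the ring of integer $n\times n$ matrices in which all row sums and column sums have one common value. It is spanned by the permutation matrices. The even permutations suffice. Indeed, modulo their span, two disjoint transpositions have sum zero and $(12)+(13)+(23)$ is zero. It follows that $2\cdot(12)$ and $3\cdot(12)$ are zero, and hence so is $(12)$. Thus $\Lambda$ is a quotient of the group ring $\Z[\mathfrak A]$.

Let $L_b$ be the matrix whose entry $(i,j)$ is the coefficient of $(j,b)$ in $\zeta_i$. The hypotheses say that $L_b\in\Lambda$ and $\sum_bL_b(\rho_b-1)=0$. The chain complex of $\Delta$ is the beginning of a free resolution of $\Z$ over $\Z[\mathfrak A]$. Therefore, the group of all such families $(L_b)$, modulo the families that come from cycles of $\Delta$, is $H_1(\mathfrak A;\Lambda)$. We show that it vanishes.

Let $V=\Z^n$ be the permutation module and $V_0$ the submodule of vectors with sum zero. A matrix in $\Lambda$ is determined by its first $n-1$ rows, which are arbitrary vectors with equal sums. Hence $\Lambda\cong V\oplus V_0^{\,n-2}$ as a right module. By Shapiro's lemma (\emph{cf.}~\cite[Chapter~III]{Brown}), $H_j(\mathfrak A;V)=H_j(\mathfrak A_{n-1};\Z)$. This group is zero for $j=1$, since $\mathfrak A_{n-1}$ is perfect. So $H_1(\mathfrak A;V_0)$ is the cokernel of
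$$
H_2(\mathfrak A_{n-1};\Z)\to H_2(\mathfrak A_n;\Z).
$$
By Schur~\cite{Schur}, the group on the right has order two for $n\geq8$, and the corresponding double cover of $\mathfrak A_n$ does not split over $\mathfrak A_{n-1}$. Hence the map is onto.
\end{proof}

\begin{prop}\label{construction}
Let $\beta$ be a Pisot number, and let $n\geq8$ be an integer that divides a power of $\beta$ in $\Z[\beta]$. For all large $k$, there is a homological Pisot substitution with dilatation $\beta^k$ whose coincidence rank is divisible by $n$.
\end{prop}
\begin{proof}
We begin with a matrix. Write $\mathbf x$ for $x\in\Z[\beta]$ regarded as a vector of $\Z[\beta]\otimes\R$. Since $\beta$ is a Pisot number, there is a vector $\mathbf w$ such that $\beta^kx$, regarded as a vector, equals $(\beta^kx)\,\mathbf w+o(1)$ as $k\to\infty$. The linear form $\mathbf x\mapsto x$ has the value $1$ at $\mathbf w$. We can therefore choose positive generators $\ell_b$, $b\in\B$, of the group $\Z[\beta]$, at least two in number, such that
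$$
\mathbf w=\sum_{b\in\B}y_b\boldsymbol\ell_b\qquad\mbox{with all }y_b>0 .
$$
Let $L:\Z^{\B}\to\Z[\beta]$ be given by $b\mapsto\ell_b$. For large $k$ and $x$ in a basis of $\Z[\beta]$, the solutions $\xi\in n\Z^{\B}$ of $L\xi=\beta^kx$ form a coset of $n\ker L$. One of them, say $Kx$, is at bounded distance from $(\beta^kx\,y_c)_{c\in\B}$. Extend $K$ linearly and put $N:=KL$. Since $LK=\beta^k$, the non-zero eigenvalues of $N$ are the conjugates of $\beta^k$. Furthermore, $LN=\beta^kL$, and the entries
$$
N_{cb}=\beta^k\ell_by_c+O(1)
$$
are divisible by $n$ and tend to infinity with $k$.

\smallskip
Now we construct the substitution. As $\mathfrak A$ is perfect and transitive, for each $i$ there is a chain $s_i$ of $\Gamma$ that leads from vertex $1$ to vertex $i$ and satisfies $\pr s_i=0$. For $b\in\B$, consider the chains
\begin{equation}\label{chains}
\omega_{i,b}:=\tr(\tfrac1nNb)+s_{i\rho_b}-s_i\qquad(1\leq i\leq n).
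\end{equation}
The cycles $\omega_{i,b}-(i,b)$ satisfy the hypotheses of Lemma~\ref{lift} with $x=Nb-b$. So there is a chain $\omega_b$ of $\Delta$ that leads from the identity to $\rho_b$, with $q_i\omega_b=\omega_{i,b}$ for all $i$.

For large $k$, we can arrange that all coefficients of $\omega_b$ are at least $3$. To see this, write $Nb=(\#\mathfrak A)x'+x''$ with $0\leq x''_c<\#\mathfrak A$. The cycle $\sum_{\gamma,c}x_c'(\gamma,c)$ is mapped by each $q_i$ to $\tr(\tfrac1n(Nb-x''))$, and its coefficients tend to infinity. What remains to be lifted belongs to a finite set that does not depend on $k$.

Fix $b_0\in\B$. By Euler's theorem, $\omega_b$ is the chain of a directed path from the identity to $\rho_b$ whose first and last edges have the label $b_0$. Let $\theta(b)$ be the word of its labels. Define $\sigma(i,b)$ to be the path of $\Gamma$ that starts at $i$ and has the label $\theta(b)$. Its chain is $\omega_{i,b}$, which contains every edge. Thus $\sigma$ is primitive and proper on $\Gamma$. With the length $\ell_b$ for the letter $(i,b)$, its dilatation is $\beta^k$. By \eqref{chains}, it acts on the cycles of $\Gamma$ as
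$$
\zeta\mapsto\tfrac1n\tr(N\pr\zeta).
$$
The non-zero eigenvalues of this map are those of $N$, so there are $d$ of them.

\smallskip
It remains to study the coincidence rank. Call two tilings in $\Omega$ \emph{parallel} if they agree after the first coordinate of each letter is deleted. Since the paths with label $\theta^j(b)$ from all $n$ starting vertices occur in $\Omega$, each parallel class has exactly $n$ elements. For each $i$, there is a tiling $T_i$ such that $\Phi^jT\to T_i$ whenever $T$ contains a tile $(0,(i,b))$. The tilings $T_1,\ldots,T_n$ form a parallel class. Applying this to $T$ and $T-\ell_b$, we obtain
$$
\iota(\beta^{kj}\ell_b)\to\pi(T_i)-\pi(T_{i\rho_b})\qquad(j\to\infty)
$$
for every edge $(i,b)$. We sum these relations along $s_i$. Since $\pr s_i=0$, this gives $\pi(T_i)=\pi(T_1)$. By minimality, every parallel class is a limit of translates of $\{T_1,\ldots,T_n\}$. Hence $\pi$ is constant on each parallel class, and the cardinality of each finite fibre is divisible by $n$. In particular, $\sigma$ is aperiodic, and Theorem~\ref{knownproper}~(ii) shows that it is homological Pisot.
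\end{proof}

\begin{thm}\label{thmchar}
Let $\beta$ be a Pisot number with minimal polynomial \eqref{minpol}, and let $p$ be a prime. Then $p$ divides the coincidence rank of some homological Pisot substitution whose dilatation is a power of $\beta$ if and only if $p$ divides $c_1,\ldots,c_d$.
\end{thm}
\begin{proof}
The condition is necessary by Theorem~\ref{thmmain}, \eqref{newton} and the identity $r_p(\beta^k)=r_p(\beta)$. If it holds, then $p^3$ divides $\beta^{3d}$ in $\Z[\beta]$, and Proposition~\ref{construction} applies with $n=p^3$.
\end{proof}

\begin{rem}
Thus the homological Pisot condition forces pure discrete spectrum for all powers of $\beta$ exactly when $\gcd(c_1,\ldots,c_d)=1$, that is, when the Newton polygon of $P$ has a horizontal edge at every prime. Theorem~\ref{thmchar} determines the primes that can divide the rank. We have not determined the set of the ranks themselves.
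\end{rem}

\end{document}
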